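# The Aubry–André formula for the measure of the spectrum beyond the almost Mathieu operator

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the Lebesgue measure of the spectrum of discrete quasiperiodic Schrödinger operators for infinite-dimensional families of potentials. It equals $|\max f-\min f-4|$, at every irrational frequency, for all small even analytic perturbations $f$ of a noncritical almost Mathieu potential and for all even analytic cosine-like $f$ at large coupling. Both facts follow from a sum rule for acceleration one, which remains valid in the presence of mobility edges. For an arbitrary even continuous $f$ the sum rule survives as a sharp inequality. Without any symmetry, we show that away from critical energies the measure of the Type I spectrum is $C^\infty$ in the frequency and real analytic in the potential.

## 1. Introduction

Let $f$ be a real continuous function of period 1, and define on $\ell^2(\mathbb Z)$
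$$(H_{\alpha,\theta}\psi)(n)=\psi(n+1)+\psi(n-1)+f(\theta+n\alpha)\psi(n).$$
We write $S(\alpha)$ for the union over $\theta$ of the spectra, and $|\cdot|$ for Lebesgue measure. The transfer matrices are
$$T_n(\theta)=A(\theta+(n-1)\alpha)\cdots A(\theta),\qquad A(\theta)=\begin{pmatrix}E-f(\theta)&-1\\1&0\end{pmatrix},$$
and $\gamma(E)$ is their Lyapunov exponent. For irrational $\alpha$ put
$$Z=\{E:\gamma(E)=0\},\qquad P=S(\alpha)\setminus Z .$$
By Kotani theory $Z$ is an essential support of the absolutely continuous spectrum. On each gap the integrated density of states lies in $\nu\alpha+\mathbb Z$ for a unique integer $\nu$, the label of the gap. Let $O$ be the union of the gaps with odd label.

For the almost Mathieu operator, $f=2\lambda\cos2\pi\theta$, Aubry and André [AA] predicted that $|S(\alpha)|=4|1-|\lambda||$. Avron, van Mouche and Simon [AMS] and Last [L2] proved the corresponding limit for rational frequencies. The passage to irrational ones was made by Last [L1, L2], Jitomirskaya and Krasovsky [JK], and Avila and Krikorian [AK]. Recently Gorodetski and Kleptsyn [GK] computed all moments of Lebesgue measure on this spectrum and proved that they depend smoothly on $\alpha$.

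The continuity part of this argument extends to general potentials [JK, JM, JMa]. The computation of the measure rests on Chambers' formula, which is special to the cosine. (An exact value is also known for certain discontinuous sawtooth potentials [KPS].) We show that the Aubry–André formula comes from just two properties of the cosine: it is even, and its acceleration is one.

Let $\mathcal A_\delta$ be the Banach space of 1-periodic functions that are bounded and holomorphic in $|\operatorname{Im}\theta|<\delta$ and real on $\mathbb R$. For $f\in\mathcal A_\delta$ let $\gamma(E,y)$ be the Lyapunov exponent on the line $\operatorname{Im}\theta=y$. For irrational $\alpha$ it is even, convex and piecewise affine in $y$, with slopes in $2\pi\mathbb Z$ [A]. Following Ge, Jitomirskaya and You [GJY], we say that $E$ is of *Type I* if the slope equals $2\pi$ on some subinterval of $(0,\delta)$. This condition is open.

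Every energy in $J=[\min f-2,\max f+2]$ is of Type I, for all irrational $\alpha$, if the following holds (see Section 2).

**(C)** For some $h\in(0,\delta)$ the curve $f(\theta+ih)$, $0\le\theta\le1$, stays at distance greater than 2 from $J$ and goes once clockwise around it.

Our main result is

**Theorem 1.** *Let $f\in\mathcal A_\delta$ be even and $\alpha$ irrational. Suppose that all energies in the convex hull of $S(\alpha)$ are of Type I. Then*
$$|P|-|Z|=|f(0)-f(1/2)|-4,\qquad |Z|+|O|=4. \tag{1}$$

**Corollary.** *(a) Let $f_0$ be even and real analytic, with exactly two critical points per period, both nondegenerate. There is $\lambda_0$ such that for $f=\lambda f_0$, $\lambda>\lambda_0$, and every irrational $\alpha$,*
$$|S(\alpha)|=\max f-\min f-4,\qquad |O|=4 .$$

*(b) Let $\lambda>0$, $2\pi\delta>\max(0,-\ln\lambda)$, and let $\alpha$ be irrational. If $g\in\mathcal A_\delta$ is even and small enough, then (1) holds for $f=2\lambda\cos2\pi\theta+g$. If also $\lambda\ne1$, then*
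$$|S(\alpha)|=|4\lambda-4+g(0)-g(1/2)|. \tag{2}$$
*If $\delta$ is large in terms of $\lambda$, the required smallness does not depend on $\alpha$.*

**Remarks.**

1. For example, adding a small multiple of $\cos4\pi\theta$ to the almost Mathieu potential leaves the measure of the spectrum unchanged if $\lambda\neq1$. If $\lambda=1$, it gives $|P|=|Z|$.
2. The potential $2\lambda\cos4\pi\theta$ shows that (1) fails without the Type I hypothesis. Evenness is needed too; see the end of Section 4.
3. The proof also gives all moments of $(1_P-1_Z)\,dE$; see (7).

One half of (1) needs no regularity at all.

**Theorem 2.** *Let $f$ be even and continuous, and $\alpha$ irrational. Then*
$$|P|-|Z|\ge|f(0)-f(1/2)|-4,\qquad |Z|+|O|\le4 .$$

Thus $|f(0)-f(1/2)|>4$ forces the Lyapunov exponent to be positive on a part of the spectrum of positive measure. The critical almost Mathieu operator shows that the constant 4 is sharp. The first inequality extends Thouless's lower bound for the cosine [T], and the second refines the Deift–Simon bound $|Z|\le4$ [DS].

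We now drop evenness. For a reduced fraction $\alpha=p/q$ let $\Delta(E,\theta)=\operatorname{tr}T_q(\theta)$, and let $\Delta_{\max}(E)$ and $\Delta_{\min}(E)$ be its extreme values over real $\theta$. Define
$$\chi_\alpha=\begin{cases}1_P-1_Z,&\alpha\notin\mathbb Q,\\ 1_{\{\Delta_{\max}>2\}}+1_{\{\Delta_{\min}<-2\}}-1,&\alpha\in\mathbb Q.\end{cases}$$
This function vanishes outside $S(\alpha)$. An energy is called *critical* if $\gamma(E)=0$ and $\gamma(E,y)>0$ for $y\neq0$.

**Theorem 3.** *Let $\alpha_0$ be irrational and $f_0\in\mathcal A_\delta$. Let $I$ be a compact interval whose endpoints lie outside the spectrum, and suppose that the spectrum in $I$ consists of Type I energies. Then there is a neighborhood of $(\alpha_0,f_0)$ in $\mathbb R\times\mathcal A_\delta$ on which, for every real polynomial $\varphi$, the function*
$$(\alpha,f)\mapsto\int_I\varphi(E)\chi_\alpha(E)\,dE$$
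*is $C^\infty$, and is real analytic in $f$. If $I$ contains no critical energy, then $|S(\alpha)\cap I|$, for irrational $\alpha$, is the restriction of a function with the same regularity.*

**Remarks.**

1. The function is given by a contour integral, formula (11). For the almost Mathieu family the smoothness is due to [GK].
2. These spectra are Cantor sets [GJY]. No arithmetic condition on $\alpha_0$ is needed.
3. Reflecting $f$ does not change $S(\alpha)$. Hence (2) holds for every small $g\in\mathcal A_\delta$, even or not, up to an error quadratic in the odd part of $g$.

The use of even and odd states goes back to [T, AMS], and the four symmetric phases of Section 3 appear in [GK]. We replace traces by the $\xi$ functions of Gesztesy and Simon [GS]. The parity relation of Lemma 3 resembles the one known for inversion symmetric insulators [FK]. The main new step is to follow the sign of a Wronskian into the complex strip, where acceleration one allows exactly one of four signs to change. The planes used in Section 4 are a version of the two-dimensional dual center of [GJYZ, GJ, GJY].

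Section 2 deals with rational approximants. Theorems 1 and 2 are proved in Section 3, and Theorem 3 in Section 4.

## 2. Rational approximants

Let $f\in\mathcal A_\delta$. We allow complex energies $z$. If the cocycle is uniformly hyperbolic on a line $\operatorname{Im}\theta=y$, its expanding direction has a nonvanishing continuous periodic section $u$, and $A(\theta)u(\theta)=\mu(\theta)u(\theta+\alpha)$.

Call $h\in(0,\delta)$ *admissible* for $(\alpha,f,z)$ if the cocycle is uniformly hyperbolic on the lines $y=\pm h$ and $\mu$ has winding number $\mp1$ there. For real $z$ it suffices to check $y=h$. Call the pair $(h,\kappa)$, $\kappa\ge0$, admissible if in addition the uniform rate of expansion on these lines exceeds $\kappa$. Both conditions make sense for all real $\alpha$ and are open.

For irrational $\alpha$ we use two known facts.

- If $\gamma(E,y_0)>0$, the cocycle is uniformly hyperbolic on the line $y_0$ if and only if $\gamma(E,\cdot)$ is affine near $y_0$. The slope is then $-2\pi$ times the winding number of $\mu$ [A].
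- The cocycle is uniformly hyperbolic on $\mathbb R$ if and only if $E\notin S(\alpha)$ [J].

So $E$ is of Type I exactly when it has an admissible $h$. In that case
$$\gamma(E,y)=\max\{\gamma(E),\gamma_1(E)+2\pi y\}\quad(0\le y\le h),\qquad \gamma_1(E)=\int_0^1\ln|\mu(\theta+ih)|\,d\theta-2\pi h .$$
The function $\gamma_1$ is continuous in $(\alpha,f,E)$. For Type I energies in the spectrum we obtain
$$E\in P\iff\gamma_1(E)>0,\qquad E\text{ is critical}\iff\gamma_1(E)=0. \tag{3}$$

Under (C), for $E\in J$, the contraction principle solves $\mu(\theta)=E-f(\theta)-1/\mu(\theta-\alpha)$ on the line $y=h$ with $|\mu|>1$. This gives an expanding invariant direction. Since $|\mu-(E-f)|<1$, the height $h$ is admissible.

**Lemma 1.** (Counting zeros) *Let $\alpha=p/q$ and let $(h,\kappa)$ be admissible. Let $t\in[-2,2]$ or $t=\pm2\cosh q\kappa$. Then $\Delta(z,\cdot)-t$ has exactly two zeros modulo $1/q$ in $|\operatorname{Im}\theta|<h$, and none on the boundary. If $z\notin\mathbb R$ and $t\in[-2,2]$, one zero lies in each open half of the strip.*

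*Proof.* On the boundary lines $\Delta=\rho+\rho^{-1}$, where $\rho(\theta)=\prod_{n=0}^{q-1}\mu(\theta+n\alpha)$ satisfies $|\rho|>e^{q\kappa}$. The function $\rho$ has period $1/q$ and winding number $\mp1$ over this period. Writing $t=s+s^{-1}$, we have
$$\Delta-t=\rho\,(1-s/\rho)(1-s^{-1}/\rho).$$
The last two factors do not wind, so the argument principle gives two zeros.

For $z\notin\mathbb R$ and $t\in[-2,2]$ there are no real zeros, by self-adjointness. Letting $\operatorname{Im}z\to\pm\infty$ shows that the winding number along $\mathbb R$ is zero. This gives the last statement. ∎

We note two consequences. First, there are no zeros between two admissible lines. Second, fix $t\in[-2,2]$ and a compact interval of energies having admissible heights. The discriminant of the two zeros is analytic in $z$ and nonzero for $z\notin\mathbb R$. Hence double zeros occur for only finitely many energies in the interval. In particular, $\Delta_{\max}$ and $\Delta_{\min}$ take the values $\pm2$ only finitely often there.

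We use the theorem of Jitomirskaya and Marx [JM, Theorem 1.1], which builds on [JK]:

*For real analytic $f$ and irrational $\alpha$ there is a sequence $p_n/q_n\to\alpha$ along which the indicator functions of $S(p_n/q_n)$ and of $\{-2\le\Delta_{\min}\le\Delta_{\max}\le2\}$ converge almost everywhere to those of $S(\alpha)$ and $Z$, respectively.*

**Lemma 2.** (Passage to the limit) *Let $\alpha$ be irrational and let $I$ be a compact interval of Type I energies. Along the above sequence, $\chi_{p_n/q_n}\to\chi_\alpha$ in $L^1(I)$.*

*Proof.* The quoted theorem gives convergence a.e. on $Z$ and outside $S(\alpha)$. It also shows that a.e. $E\in P$ eventually lies in $S(p_n/q_n)$. For such $E$, apart from a finite set, $\chi_{p_n/q_n}(E)=1$ unless $E$ belongs to
$$N_n=\{E:\ \Delta_{\max}(E)\in(-2,2)\ \text{or}\ \Delta_{\min}(E)\in(-2,2)\}.$$
It is therefore enough to show that $|N_n\cap\{\gamma\ge\beta\}|\to0$ for every $\beta>0$. We do this by a bandwidth estimate in the spirit of [L1].

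Write $p/q=p_n/q_n$, and let $E_l(k,\theta)$, $1\le l\le q$, be the solutions of $\Delta=2\cos k$. They are simple for $0<k<\pi$. If $\Delta_{\max}(E)$ or $\Delta_{\min}(E)$ equals $2\cos k$, then $\prod_l(E-E_l(k,\theta))$ vanishes for some $\theta$ but never changes sign. Hence $E$ is one of the $2q$ numbers $\max_\theta E_l(k,\theta)$, $\min_\theta E_l(k,\theta)$. These are Lipschitz functions of $k$, and at a.e. $k$ each has derivative $\partial_kE_l(k,\theta)$ for an extremizing $\theta$.

Let $\psi$ be the Bloch solution at $E=E_l(k,\theta)$, normalized in $\ell^2$ over a period, and put
$$\Phi_m=\begin{pmatrix}\psi(m)&\bar\psi(m)\\ \psi(m-1)&\bar\psi(m-1)\end{pmatrix}.$$
First order perturbation theory gives $|\partial_kE_l|=|\det\Phi_m|$ for every $m$. Also $T_L(\theta+mp/q)=\Phi_{m+L}\Phi_m^{-1}$ and $\sum_{m=1}^q\|\Phi_m\|^2\le4$. Therefore
$$|\partial_kE_l|\sum_{m=1}^q\|T_L(\theta+mp/q)\|\le4 .$$
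Fix $L$ and let $n\to\infty$. The sum divided by $q$ converges, uniformly in $\theta$ and in bounded $E$, to the integral of $\|T_L\|$ at frequency $\alpha$. This integral is at least $e^{L\gamma(E)}$. So for large $n$ we have $|\partial_kE_l|\le8e^{-L\beta}/q$ wherever $\gamma(E)\ge\beta$. It follows that $|N_n\cap\{\gamma\ge\beta\}|\le16\pi e^{-L\beta}$, and $L$ is arbitrary. ∎

## 3. Proof of Theorems 1 and 2

In this section $f$ is even. Put
$$c_1=0,\quad c_2=\tfrac12,\quad c_3=-\tfrac\alpha2,\quad c_4=\tfrac{1-\alpha}2,\qquad r_1=r_2=0,\quad r_3=r_4=1 .$$
Since $2c_j+r_j\alpha\in\mathbb Z$, the potential of $H_{\alpha,c_j}$ is invariant under $n\mapsto r_j-n$. For $\operatorname{Im}z>0$ let $\psi$ be the solution of $H_{\alpha,c_j}\psi=z\psi$ that is $\ell^2$ at $+\infty$. Define
$$m_j=\frac{\psi(0)}{\psi(1)-\psi(-1)}\quad(j=1,2),\qquad m_j=\frac{\psi(1)+\psi(0)}{\psi(1)-\psi(0)}\quad(j=3,4).$$
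These are Herglotz functions. The first two are diagonal Green functions, and the last two are real Möbius transforms of half-line Weyl functions.

Let $W(\phi,\psi)=\phi(0)\psi(1)-\phi(1)\psi(0)$. At a real energy outside the spectrum of $H_{\alpha,c_j}$, the value of $m_j$ is real and has the sign
$$s_j=\operatorname{sgn}W\big(\psi(r_j-\cdot),\psi\big)\ne0 .$$

Put $\xi_j(E)=\pi^{-1}\arg m_j(E+i0)\in[0,1]$. As $z\to\infty$,
$$m_j=-z^{-1}\big(1+f(c_j)z^{-1}+\cdots\big)\quad(j=1,2),\qquad m_j=-\big(1+2z^{-1}+\cdots\big)\quad(j=3,4).$$
The exponential Herglotz representation gives
$$\frac{m_2}{m_1}=\exp\int\frac{\xi_2-\xi_1}{E-z}\,dE,\qquad -m_j=\exp\int\frac{\xi_j-1}{E-z}\,dE\quad(j=3,4). \tag{4}$$
Comparing coefficients of $z^{-1}$, we find
$$\int(\xi_2-\xi_1)\,dE=f(0)-f(1/2),\qquad \int(1-\xi_3)\,dE=\int(1-\xi_4)\,dE=2. \tag{5}$$

For $\sigma\in\{+,-\}^4$ let $\Xi^\sigma$ be the sum of four terms, the $j$th being $\xi_j$ if $\sigma_j=+$ and $1-\xi_j$ if $\sigma_j=-$. In a gap, $\Xi^\sigma$ is the number of $j$ with $s_j\ne\sigma_j$. For $\sigma^0=(+,-,-,-)$, (5) gives
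$$\int(1-\Xi^{\sigma^0})\,dE=f(0)-f(1/2)-4. \tag{6}$$

**Lemma 3.** (Parity) *Let $f$ be even and continuous, and $\alpha$ irrational. In a gap with label $\nu$ we have $s_1s_2=s_3s_4=(-1)^\nu$.*

*Proof.* By uniform hyperbolicity we can choose a real nonzero solution $\psi^\theta$, decaying at $+\infty$, continuously in $\theta\in\mathbb R$, so that
$$\psi^{\theta+1}=\varepsilon\psi^\theta,\qquad \psi^\theta(n+1)=a(\theta)\psi^{\theta+\alpha}(n).$$
Here $a$ has a constant sign $\varepsilon'$. The projective degree of the stable direction is $\pm\nu$ [J], so $\varepsilon=(-1)^\nu$.

The sequence $\phi^\theta(n)=\psi^{-\theta}(-n)$ solves the equation with phase $\theta$ and decays at $-\infty$. Hence $W(\phi^\theta,\psi^\theta)$ has a constant sign $s$. At $\theta=c_1,\dots,c_4$ the reflected solution $\psi^\theta(r_j-\cdot)$ equals $\phi^\theta$ multiplied by $1$, $\varepsilon$, $a(c_3)$, $\varepsilon a(c_4)$, respectively. Thus $(s_1,\dots,s_4)=(s,\varepsilon s,\varepsilon's,\varepsilon\varepsilon's)$. ∎

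*Proof of Theorem 2.* For a.e. $\theta$ the set $Z$ is an essential support of the absolutely continuous spectrum of the half-line operator [S]. By Remling's theorem [R], all right limits of that operator are reflectionless on $Z$. By minimality, these include each $H_{\alpha,c_j}$. So for a.e. $E\in Z$ the boundary value of $\psi(r_j-\cdot)$ is a multiple of $\bar\psi$. Then $m_j(E+i0)$ is purely imaginary, and $\xi_j=1/2$.

Consequently $\Xi^{\sigma^0}=2$ a.e. on $Z$. In the gaps $\Xi^{\sigma^0}$ is odd by Lemma 3, hence at least 1. On $P$ it is at least 0. Thus $1-\Xi^{\sigma^0}\le\chi_\alpha$ a.e. Now (6), applied to $f$ and to $f(\cdot+1/2)$, gives the first inequality.

The nonnegative function $2-\xi_3-\xi_4$ has integral 4. It equals 1 a.e. on $Z$ and, by Lemma 3, on $O$. This gives the second inequality. ∎

**Lemma 4.** (The four signs) *Let $f\in\mathcal A_\delta$ be even, $\alpha$ irrational, and $I$ a compact interval of Type I energies. There is $\sigma\in\{+,-\}^4$ such that $\Xi^\sigma=1-\chi_\alpha$ a.e. on $I$. The same $\sigma$ works for all sufficiently small even perturbations of $f$.*

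*Proof.* Let $E$ be real. At the phase $c_j+iy$, the reflection $n\mapsto r_j-n$ takes the potential to its complex conjugate. Suppose that the transfer matrices along this orbit are uniformly hyperbolic, and let $\psi$ be the solution decaying at $+\infty$. Then $\tilde\psi(n)=\overline{\psi(r_j-n)}$ is a solution decaying at $-\infty$.

The identity $W(\tilde\phi,\tilde\psi)=-\overline{W(\phi,\psi)}$ shows that the nonzero number $W(\tilde\psi,\psi)$ is real. Its sign $s_j(y)$ does not depend on the normalization of $\psi$, is locally constant in the parameters, and equals $s_j$ at $y=0$.

Set $\sigma_j=s_j(h)$, where $h$ is admissible. For rational frequencies this does not depend on $h$, since by Lemma 1 we have $\Delta\notin[-2,2]$ between two admissible lines. By local constancy the same holds for irrational frequencies. Covering $I$ by finitely many intervals, we obtain a single $\sigma$ for all $E\in I$ and all nearby frequencies and even potentials.

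We prove the identity first for a nearby rational frequency $p/q$. The function $\Delta(E,\cdot)$ is even and has period $1/q$. So $\Delta=F(x)$ with $x=\cos2\pi q\theta$, where $F$ is holomorphic in an ellipse and real on its major axis $[-x_h,x_h]$. By Lemma 1, $F$ takes each value in $[-2,2]$ exactly once in the ellipse, necessarily on this axis. Therefore $\{x\in[-x_h,x_h]:|F(x)|\le2\}$ is an interval, with $F>2$ on one side of it and $F<-2$ on the other.

Two of the integers $2qc_j$ are even and two are odd. So as $y$ goes from $0$ to $h$, two of the points $c_j+iy$ trace $[1,x_h]$, and the other two trace $[-x_h,-1]$ from right to left. We claim that for each such pair $j,j'$,
$$s_{j'}(y)=s_j(y)\operatorname{sgn}\Delta\qquad\text{whenever }|\Delta|>2 .$$
Indeed, $c_{j'}\equiv c_j+kp/q\pmod1$ for an integer $k$, and then $r_{j'}+2k=r_j+lq$ for an integer $l$. If $l$ were even we would have $r_j=r_{j'}$ and $q\mid k$, which is impossible. So $l$ is odd. The two operators are translates of each other, and their reflections differ by the translation $lq$. Hence the two Wronskians differ by an odd power of the Floquet multiplier of $\psi$, which has the sign of $\Delta$. This proves the claim.

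Consider the pair moving towards the end of the axis where $F>2$. There are three cases, according to the value of $F$ at the starting point.

- If $F>2$, then $F>2$ along the whole path and neither sign changes. The pair contributes 0 to $\Xi^\sigma$.
- If $|F|<2$, then $E$ is inside a band of the two periodic operators, which are reflectionless there. The pair contributes $\frac12+\frac12$.
- If $F<-2$, then by the claim exactly one of $s_j,s_{j'}$ differs from its value at $y=h$. The pair contributes 1.

The first case occurs precisely when $\Delta_{\max}>2$. So, outside a finite set of energies, this pair contributes $1-1_{\{\Delta_{\max}>2\}}$. In the same way the other pair contributes $1-1_{\{\Delta_{\min}<-2\}}$. The total is $1-\chi_{p/q}$.

Now let $p/q\to\alpha$ as in Lemma 2. The functions $m_j$ converge in the upper half-plane by strong resolvent convergence. Hence the $\xi_j$ converge weak-$*$, and the identity passes to the limit. ∎

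*Proof of Theorem 1.* Apply Lemma 4 to an interval containing $S(\alpha)$ in its interior. The asymptotics of $m_j$ show that $(s_1,\dots,s_4)$ equals $(-,-,-,-)$ above the spectrum and $(+,+,-,-)$ below it. Each of these vectors differs from $\sigma$ in exactly one place. So $\sigma$ is $\sigma^0$ or $(-,+,-,-)$. Replacing $f$ by $f(\cdot+1/2)$ exchanges the two cases, so we may assume $\sigma=\sigma^0$.

Then $1-\Xi^{\sigma^0}=\chi_\alpha$ a.e. on $\mathbb R$, and (6) gives $|P|-|Z|=f(0)-f(1/2)-4$. Comparison with Theorem 2 shows that $f(0)\ge f(1/2)$. This proves the first identity.

On $P$ we have $\Xi^{\sigma^0}=0$, so $\xi_3=\xi_4=1$ a.e. there. In each gap exactly one sign differs from $\sigma^0$. By Lemma 3, it is $s_3$ or $s_4$ if and only if the label is odd. Hence $2-\xi_3-\xi_4=1_Z+1_O$ a.e., and (5) gives the second identity. ∎

With the normalization $\sigma=\sigma^0$, formula (4) yields the stronger statement
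$$\exp\left(\int_P\frac{dE}{E-z}-\int_Z\frac{dE}{E-z}\right)=\frac{m_2(z)m_3(z)m_4(z)}{m_1(z)}. \tag{7}$$
Expanding at infinity expresses every moment of $\chi_\alpha\,dE$ as a polynomial in finitely many of the values $f(c_j+n\alpha)$. For the cosine these are the polynomials of [GK].

*Proof of the Corollary.* (a) We have $f_0=F(\cos2\pi\theta)$ with $F$ holomorphic near $[-1,1]$ and $F'\ne0$ on this segment. So $F$ is univalent on a thin ellipse. It follows that for some $h$ the curve $f_0(\theta+ih)$ goes once clockwise around $[\min f_0,\max f_0]$, at a distance $d>0$. For large $\lambda$, condition (C) holds and $\gamma_1\ge\ln(\lambda d-3)-2\pi h>0$ on $J$. Thus $Z$ is empty, and Theorem 1 applies.

(b) For $g=0$ we have $\gamma(E,y)=\max\{\gamma(E),\ln\lambda+2\pi|y|\}$, and $\gamma(E)=\max(0,\ln\lambda)$ on the spectrum [A]. All real energies are of Type I in a wide enough strip, and $\sigma=\sigma^0$ by the proof of Theorem 1.

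The energies in the spectrum have an admissible height $h<\delta$. Cover the spectrum by finitely many intervals, with endpoints in gaps, on which this height is admissible. For small even $g$ they still cover the spectrum, and Lemma 4 holds on each with $\sigma=\sigma^0$. Since $\Xi^{\sigma^0}$ is constant on each gap, $1-\Xi^{\sigma^0}=\chi_\alpha$ a.e. on $\mathbb R$. Then (1) follows as before.

Moreover, $\gamma_1$ is close to $\ln\lambda$ on these intervals. By (3), $Z$ is empty if $\lambda>1$ and $P$ is empty if $\lambda<1$. This gives (2). If $\delta$ is large and $g$ is small, then (C) holds with $h=\delta/2$, and the bound $|\mu-(E-f)|<1$ makes $\gamma_1$ close to $\ln\lambda$ uniformly in $\alpha$. ∎

## 4. Proof of Theorem 3

When $f$ is not even, $H$ has no reflection symmetry. We use the Aubry dual instead, and replace the four signs by orientations of four real planes.

We may cut $I$ at points of gaps and discard pieces that contain no spectrum. If there are no critical energies, then by (3) we can arrange that $\gamma_1$ has a constant sign on each piece, also for nearby parameters. So the last assertion of the theorem follows from the first. Since Type I is an open condition, we may assume that all energies in $I=[a,b]$ are of Type I, and that $a,b\notin S(\alpha_0)$.

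Let $h$ be admissible for $E\in I$, and take $\kappa$ with $\gamma(E)<\kappa<\gamma(E,h)$. By unique ergodicity and Furman's uniform upper bound [F],
$$(h,\kappa)\text{ is admissible},\qquad \limsup_{n\to\infty}\frac1n\ln\sup_{\theta\in\mathbb R}\|T_n(\theta)\|<\kappa. \tag{8}$$
Both conditions are open. The first passes to smaller $\kappa$, and the second to larger $\kappa$. A partition of unity therefore gives a continuous $\kappa_*(E)>0$ satisfying (8), with a suitable $h$, for all $E\in I$ and all $(\alpha,f)$ in a convex neighborhood $\mathcal N$ of $(\alpha_0,f_0)$. We shrink $\mathcal N$ below when necessary. The parameter set
$$\Omega=\{(\alpha,f,E,\kappa):\ (\alpha,f)\in\mathcal N,\ E\in I,\ 0\le\kappa\le\kappa_*(E)\}$$
is contractible. When $\kappa=0$ we also allow complex energies $z$ in a thin rectangle $\mathcal U$ around $I$.

For each of the four indices $j=(\epsilon,\tau)\in\{\pm1\}\times\{0,1\}$, consider functions with $u(\theta+1)=(-1)^\tau u(\theta)$ and the operator
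$$D_ju(\theta)=\epsilon e^{\kappa}u(\theta+\alpha)+\epsilon e^{-\kappa}u(\theta-\alpha)+(f(\theta)-z)u(\theta).$$
We omit $j$ when it is fixed. If $(h,\kappa)$ is admissible, then $D$ is invertible in $L^2$ on the lines $\operatorname{Im}\theta=\pm h$, with
$$D^{-1}u(\theta)=\sum_n\epsilon^ne^{\kappa n}G(0,n;\theta)\,u(\theta+n\alpha), \tag{9}$$
where $G$ is the Green function of $H_{\alpha,\theta}-z$. The same formula inverts $D$ on the real line if $\kappa=0$ and $z\notin S(\alpha)$. By (8), it also does so for $\kappa=\kappa_*(E)$, with $G$ replaced by the one-sided Green function supported on $n<0$.

For trigonometric polynomials $v,u$ of parity $\tau$ put
$$\langle v,u\rangle_y=\int_0^1(v\,D^{-1}u)(\theta+iy)\,d\theta,$$
and define the bilinear forms
$$B=\langle\cdot,\cdot\rangle_{-h}-\langle\cdot,\cdot\rangle_h,\qquad B^+=\langle\cdot,\cdot\rangle_0-\langle\cdot,\cdot\rangle_h,\qquad B^-=B-B^+ .$$
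The forms $B^\pm$ are defined when $D$ is invertible on the real line. All three are continuous in the parameters, by (9).

For $\kappa=0$ the forms are symmetric, holomorphic in $z$ and in the complexified $f$, and $C^\infty$ in all parameters. For the last point, note that $\partial_\alpha H$ is multiplication by $nf'(\theta+n\alpha)$. Each derivative therefore costs only a power of $n$ in the exponentially convergent series (9).

For real $z$ and real $v,u$, the values $\langle v,u\rangle_{\pm y}$ are complex conjugate. Hence
$$B=-2i\operatorname{Im}\langle\cdot,\cdot\rangle_h,\qquad B^-=-\overline{B^+},\qquad B=2i\operatorname{Im}B^+ .$$

Suppose that $\alpha=p/q$. Then $D$ acts on the vector $\mathbf u(\theta)=(u(\theta+n\alpha))_{n=0}^{q-1}$ by a matrix $\mathsf D(\theta)$, and Floquet theory gives
$$\det\mathsf D(\theta)=\pm(\Delta(z,\theta)-t),\qquad t=2\eta\cosh q\kappa,\qquad \eta=\epsilon^q(-1)^{\tau p}.$$
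Two indices $j$ have $\eta=1$, and two have $\eta=-1$. Each of our forms is $2\pi i$ times the sum of the residues of $\mathbf v^T\mathsf D^{-1}\mathbf u$ at the zeros of $\Delta-t$, modulo $1/q$, in the relevant strip.

A simple zero $\vartheta$ contributes a form of rank one. Its factors are nonzero linear combinations of evaluations on the orbit $\vartheta+\mathbb Z\alpha$. In particular, the factors coming from distinct zeros are linearly independent.

**Lemma 5.** (Ranks) *The forms do not depend on the admissible height. The form $B$ has rank two, and the forms $B^\pm$ have rank one.*

*Proof.* We first show that the ranks are locally constant. Let $y<y'$ be two of the lines. In Fourier coefficients, $L^2$ of the line $y$ is the space $\ell^2_y$ with norm $(\sum|u_n|^2e^{-4\pi ny})^{1/2}$. Let $R$ and $R'$ be the inverses of $D$ on $\ell^2_y$ and $\ell^2_{y'}$. The corresponding form has the rank of
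$$R'-R:\ \ell^2_y\cap\ell^2_{y'}\to Y:=\ell^2_y+\ell^2_{y'}.$$
The range of this map lies in $\ker_YD$.

Let $\Pi$ be the projection onto $n\ge0$ and $K=[D,\Pi]$. Then $|K_{nk}|\le Ce^{-2\pi\delta(|n|+|k|)}$, so $K$ is of trace class from $Y$ to $\ell^2_y\cap\ell^2_{y'}$. If $\phi\in\ker_YD$, then
$$K\phi=D\Pi\phi=-D(1-\Pi)\phi,\qquad \Pi\phi\in\ell^2_{y'},\qquad(1-\Pi)\phi\in\ell^2_y .$$
Hence $(R'-R)K\phi=\phi$. Thus $(R'-R)K$ is a projection onto the range of $R'-R$, and the rank equals $\operatorname{tr}(R'-R)K$. This trace is continuous in the parameters by dominated convergence, so the rank is locally constant.

It remains to consider rational $\alpha$. By Lemma 1 there are no poles between admissible lines, so the height is immaterial. When $B^\pm$ is defined, Lemma 1 and conjugation symmetry give exactly one zero in each half-strip. So $B^\pm$ has rank one. At $E=a$, $\kappa=0$ there are two distinct simple zeros, so $B$ has rank two there. By connectedness it has rank two everywhere. ∎

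Let $Q_j$ be the space of real trigonometric polynomials of parity $\tau$, modulo those $u$ with $B(\cdot,u)=0$. By compactness, there is a finite-dimensional space $\mathcal P$ of such polynomials on which $B$ has rank two throughout $\Omega$. Hence $Q_j$ is a real plane bundle over $\Omega$.

When $D$ is invertible on the real line, write $B^+(v,u)=\ell'(v)\ell(u)$. Since $B=B^+-\overline{B^+}$ has rank two, $\ell$ induces a real linear isomorphism $Q_j\to\mathbb C$. It is unique up to a complex factor, so it defines an orientation of $Q_j$. We call this the *complex orientation*. It is defined and continuous on the connected set $\kappa=\kappa_*(E)$. Extend it from there to all of $\Omega$, and call the result the *positive* orientation.

**Lemma 6.** (The four orientations) *Let $\alpha=p/q$, $E\in I$ and $\kappa=0$. Consider the two indices with $\eta=1$. If $\Delta_{\max}(E)<2$, both complex orientations are positive. If $\Delta_{\min}(E)>2$, exactly one of them is positive. The same holds for $\eta=-1$, with $-\Delta$ in place of $\Delta$.*

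*Proof.* Let $\kappa$ increase from 0 to $\kappa_*(E)$. Then $t=2\cosh q\kappa$ increases from 2 to a value above $\Delta_{\max}$, by (8). If $\Delta_{\max}<2$, then $D$ stays invertible on the real line, and the first assertion follows.

Let $\Delta_{\min}>2$. Choose a real $\theta_0$ with $\partial_\theta\Delta(E,\theta_0)\ne0$, and put $c(\theta)=\sin\pi q(\theta-\theta_0)$. If $j=(\epsilon,\tau)$ is one of the two indices, the other is $j'=((-1)^p\epsilon,\tau+q\bmod2)$. We have $D_{j'}(cu)=cD_ju$, so multiplication by $c$ induces a map $Q_j\to Q_{j'}$, continuous in $\kappa$.

The class of $u$ vanishes exactly when $D^{-1}u$ has no poles in the strip. So this map is invertible unless $c$ vanishes at a zero of $\Delta-t$. That happens for exactly one value $\kappa_0\in(0,\kappa_*(E))$, determined by $t=\Delta(E,\theta_0)$.

Near $\kappa_0$ the two zeros $\vartheta_1,\vartheta_2$ are real and simple, and one of them crosses $\theta_0$ transversally. In the coordinates given by the evaluation functionals at these zeros, our map is $\operatorname{diag}(c(\vartheta_1),c(\vartheta_2))$. Its determinant therefore changes sign exactly once.

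At $\kappa=0$ and at $\kappa=\kappa_*(E)$ the zeros are not real, and the map multiplies $\ell$ by a nonzero complex number. So it preserves the complex orientations at both ends. It then preserves the positive orientations at $\kappa_*(E)$ and reverses them at $0$. This proves the second assertion. The case $\eta=-1$ is identical. ∎

From now on $\kappa=0$. For $E\in I$, the form $\mathsf b=B/2i$ is real and symmetric on $\mathcal P$. At $E=a$ it equals $\operatorname{Im}\ell^2$, so it has signature $(1,1)$. Since its rank is constant, the same is true on all of $I$.

Fix a basis of $\mathcal P$. Let $\lambda_+>0>\lambda_-$ be the two nonzero eigenvalues of the matrix of $\mathsf b$, with unit eigenvectors $u_\pm$ chosen continuously. Put
$$e,\ e'=\frac{u_+}{\sqrt{2\lambda_+}}\pm\frac{u_-}{\sqrt{-2\lambda_-}},$$
ordered so that $(e,e')$ is a positive basis of $Q_j$. As $\lambda_\pm$ are simple, $e$ and $e'$ extend holomorphically to a thin rectangle $\mathcal U$, with the same regularity in $(\alpha,f)$ as $B$. They satisfy $\mathsf b(e,e)=\mathsf b(e',e')=0$ and $\mathsf b(e,e')=1$. Define
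$$M_j(z)=B^+(e(z),e(z)),\qquad M_j'(z)=B^+(e'(z),e'(z)).$$

The forms $B^\pm$ are symmetric of rank one, and they take opposite values on $(e,e)$ and on $(e',e')$. So $B^+(e,e')^2=B^-(e,e')^2=MM'$. Since $B^+(e,e')+B^-(e,e')=2i$, both numbers equal $i$. Thus
$$MM'=-1. \tag{10}$$
In particular $M$ does not vanish in $\mathcal U\setminus S(\alpha)$.

If $E$ is real and $D$ is invertible on the real line, write $B^+=\ell^2$. Then $M=\ell(e)^2$ is real, and
$$1=\operatorname{Im}\big(\ell(e)\ell(e')\big)=\operatorname{sgn}(M)\,\operatorname{Im}\big(\overline{\ell(e)}\,\ell(e')\big).$$
So $M(E)>0$ if and only if the complex orientation is positive.

Fix the branch of $\log M_j$ in the upper half of $\mathcal U$ by requiring $\arg M_j(a)\in\{0,\pi\}$.

**Lemma 7.** (Boundary values) *Let $\alpha=p/q$. Then $M_j$ has only algebraic singularities on $I$, and outside a finite subset of $I$,*
$$\frac1\pi\sum_j\arg M_j(E+i0)=1+\chi_{p/q}(E).$$

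*Proof.* For nonreal $z$, let $\varrho_\pm$ be the residues of $\mathbf e^T\mathsf D^{-1}\mathbf e$ at the zeros in the upper and lower half-strips. Then $M=2\pi i\varrho_+$, and $\varrho_-=-\varrho_+$ because $B(e,e)=0$. Hence $M^2=4\pi^2\varrho_+\varrho_-$. This expression is symmetric in the two zeros, so it is meromorphic in $\mathcal U$. At each $E\in I$ we therefore have $M(z)\sim C(z-E)^r$ with $C\neq0$ and $2r\in\mathbb Z$.

The operator $D+z$ is self-adjoint on the real line. It has no eigenvalue in $I$, since $\Delta(E,\cdot)-t$ is never identically zero. By the spectral theorem, $yM(E+iy)\to0$ as $y\downarrow0$, and the same holds for $M'$. Now (10) gives $|r|<1$. So the jumps of $\arg M(E+i0)$ are at most $\pi/2$ in absolute value.

Exclude the finitely many energies where $r\ne0$ or the zeros coincide. If $t\notin[\Delta_{\min},\Delta_{\max}]$, then $M(E)$ is real. If $\Delta_{\min}<t<\Delta_{\max}$, then the zeros and the residues are real, so $M(E+i0)$ is purely imaginary. Its imaginary part is positive, because $\langle e,e\rangle_h$ is real and $\operatorname{Im}\langle e,e\rangle_0\ge0$ at $E+i0$. By the bound on the jumps, our branch of the argument takes only the values $0,\pi/2,\pi$ on the remaining energies of $I$.

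By Lemma 6, the sum of $\pi^{-1}\arg M_j$ over the two indices with $\eta=1$ is

- $0$ if $\Delta_{\max}<2$;
- $\frac12+\frac12$ if $\Delta_{\min}<2<\Delta_{\max}$;
- $1$ if $\Delta_{\min}>2$.

So this pair contributes $1_{\{\Delta_{\max}>2\}}$. Likewise the other pair contributes $1_{\{\Delta_{\min}<-2\}}$. ∎

We can now finish the proof. Fix a path $\Gamma$ from $a$ to $b$ in the upper half of $\mathcal U$. The singularities of $\log M_j$ on $I$ are logarithmic. For rational $\alpha$, Lemma 7 and Cauchy's theorem therefore give
$$\int_I\varphi\,\chi_\alpha\,dE=\frac1\pi\operatorname{Im}\int_\Gamma\varphi(z)\sum_j\log M_j(z)\,dz-\int_I\varphi\,dE. \tag{11}$$
The path $\Gamma$ avoids $S(\alpha)$ for all $(\alpha,f)\in\mathcal N$. So the right-hand side is $C^\infty$ on $\mathcal N$ and real analytic in $f$. By Lemma 2, (11) extends to irrational $\alpha$. This proves Theorem 3. ∎

**Remark.** Irrationality of $\alpha_0$ was used only to find admissible heights and to obtain (8). For $f_0=2\lambda\cos2\pi\theta$, condition (8) holds at every real $\alpha_0$ if we take first $\kappa$ and then $h$ large. Hence, for $f=2\lambda\cos2\pi\theta+\varepsilon\sin4\pi\theta$ with small $\varepsilon\ne0$, the integral $\int\chi_\alpha\,dE$ is smooth on the whole circle of frequencies.

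At $\alpha=0$ this integral equals $\max f-\min f-4$. At $\alpha=1/2$ we have $\Delta=(E-f(\theta))(E-f(\theta+1/2))-2$. The set $\{\Delta_{\min}<-2\}$ is then $(\min f,\max f)$. The set $\{\Delta_{\max}\le2\}$ is the intersection over $\theta$ of the intervals
$$|E-\varepsilon\sin4\pi\theta|\le2\sqrt{1+\lambda^2\cos^22\pi\theta},$$
which has length less than 4, as one sees by taking $\theta$ near $1/4$. So the integral is strictly larger at $\alpha=1/2$ than at $\alpha=0$. Without evenness, therefore, $|P|-|Z|$ depends on the frequency.
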